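\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\EL}{\mathcal{EL}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}

\begin{document}

\title[Uniform homeomorphisms of the space of ending laminations]{On the uniform homeomorphisms of the space of ending laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Liouville theorem for the space of ending laminations of an orientable surface of finite type and complexity at least two. A homeomorphism between connected open subsets of two such spaces which is locally uniformly continuous in both directions, for the visual metrics, is induced by an isomorphism of the curve graphs. With the two classical exceptions, the extended mapping class group is therefore the full group of uniform homeomorphisms of the space of ending laminations. It also follows that the curve graph is rigid under sublinear bilipschitz equivalences.
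\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S=S_{g,p}$ denotes a connected orientable surface of genus $g$ with $p$ punctures, whose complexity $\xi(S)=3g-3+p$ is at least $2$, and $S'$ denotes a second surface of this kind. Let $\EL(S)$ be the set of \emph{ending laminations} of $S$, that is, of minimal filling geodesic laminations. With the Thurston topology, $\EL(S)$ is the Gromov boundary of the curve graph $\C(S)$ \cite{Kla,Ham}. It thus carries visual metrics, and these all define the same uniform structure. We call a bijection a \emph{uniform homeomorphism} if it and its inverse are uniformly continuous. A homeomorphism between open sets is \emph{locally uniform} if it restricts to a uniform homeomorphism on a neighbourhood of each point. Our main result is:

\begin{theorem}\label{main}
Let $U\subset\EL(S)$ and $U'\subset\EL(S')$ be non-empty open sets and let $f:U\to U'$ be a locally uniform homeomorphism. Then near each point of $U$ the map $f$ is induced by an isomorphism $\C(S)\to\C(S')$. If $U$ is connected, then exactly one isomorphism induces $f$ on the whole of $U$.
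\end{theorem}

No condition is imposed on the moduli of continuity. In particular, the theorem applies to bi-H\"older, quasisymmetric and quasi-M\"obius maps.

\begin{corollary}\label{global}
Suppose that neither $S$ nor $S'$ is $S_{1,2}$ or $S_{2,0}$. Then the extended mapping class group $\Gamma^*(S)$ maps isomorphically onto the group of uniform homeomorphisms of $\EL(S)$. If a non-empty open subset of $\EL(S)$ is uniformly homeomorphic to an open subset of $\EL(S')$, then $S$ and $S'$ are homeomorphic.
\end{corollary}

The two excluded surfaces have the same curve graphs as $S_{0,5}$ and $S_{0,6}$ respectively, so they are covered as well.

Charitos, Papadoperakis and Papadopoulos \cite{CPP} showed that, outside a few small surfaces, $\Gamma^*(S)$ is the homeomorphism group of the space of all geodesic laminations with the Thurston topology. Related theorems are proved in \cite{Papa,Ohs,Ohs2,OP}. In these results the information is carried by the failure of the Hausdorff separation axiom, which records inclusions or disjointness between laminations. It is observed in \cite{CPP} that rigidity is lost when one passes to the Hausdorff topology. It is also lost on the metrizable subspace $\EL(S)$. Indeed, for a punctured sphere $\EL(S)$ is a N\"obeling space \cite{HP,Gab2}, and has uncountably many homeomorphisms. So continuity cannot replace uniform continuity in Theorem \ref{main}. On a compact space the two notions agree, and Theorem \ref{main} may be viewed as the form that topological rigidity takes for the non-compact boundary $\EL(S)$.

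The closest earlier result is the theorem of Rafi and Schleimer \cite{RS} that every quasi-isometry of $\C(S)$ is at bounded distance from an automorphism. It gives the conclusion of Theorem \ref{main} when $f$ is the boundary map of a quasi-isometry of the whole curve graph. To our knowledge, nothing was known for bi-H\"older maps, or for maps defined only on an open set. Theorem \ref{main} contains the theorem of \cite{RS}, and it gives the following extension to the sublinear bilipschitz equivalences of Cornulier \cite{Cor}, whose definition is recalled in \S\ref{s:cor}.

\begin{corollary}\label{sbe}
Every sublinear bilipschitz equivalence $\C(S)\to\C(S')$ is sublinearly close to a unique isomorphism.
\end{corollary}

We also obtain a counterpart of the theorem of \cite{CPP} for a Hausdorff space. Let $\widehat{\EL}(S)$ be the Samuel compactification of $\EL(S)$, the smallest one to which all bounded uniformly continuous real functions extend. It is compact, connected and Hausdorff, but not metrizable.

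\begin{corollary}\label{samuel}
If $S$ is not $S_{1,2}$ or $S_{2,0}$, then $\Gamma^*(S)$ maps isomorphically onto the group of all homeomorphisms of $\widehat{\EL}(S)$.
\end{corollary}

Theorem \ref{main} is proved in \S\ref{s:proof}. As in \cite{CPP}, the aim is to extract from $f$ a simplicial map between curve graphs. Rafi and Schleimer use the connectedness of $\EL(S)$ to control subsurface projections, and we take this idea from them. Their proof goes on to build a quasi-isometry of the whole mapping class group, and this requires control that is uniform over all scales. We have no such control, and we work at one scale at a time. In \S\ref{s:chains} we show that the number of steps of size $\varepsilon$ needed to travel in $\EL(S)$ is governed by the geometry of the part of the mapping class group that lies over a ball of $\C(S)$. The truncation used there is a version of the gate maps of \cite{BKMM,BHS2}. It follows in \S\ref{s:action} that $f$ induces quasi-isometric embeddings of curve stabilizers. We then recognize Dehn twists with the help of the quasiflats theorem of Behrstock, Hagen and Sisto \cite{BHS}, from whom we also borrow the use of hinges and of coarse intersections of orthants. The inverse of $f$ is used in an essential way, and we make no claim about uniform embeddings whose image is not open.

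\section{Definitions and Preliminaries}\label{s:def}

Objects attached to $S'$ are marked with a prime. We write $\xi=\xi(S)$, and $d$ for the distance in the hyperbolic graph $\C(S)$ \cite{MM1}. Let $\Gamma$ be the mapping class group of $S$, with a finite symmetric generating set and the left-invariant word metric $d_\Gamma$. We fix a complete marking $m$ and a base curve $o$ of $m$. The symbol $O(1)$ stands for a quantity bounded in terms of these choices.

The Gromov product at a vertex $c$ is written $(u|v)_c$, and $(u|v)=(u|v)_o$. In such a product, an element $g\in\Gamma$ stands for the curve $go$. For $u,v\in\C(S)\cup\EL(S)$ we have
\begin{equation}\label{base}
(u|v)_c=d(o,c)+(u|v)-(c|u)-(c|v)+O(1).
\end{equation}
We fix a visual metric on $\EL(S)$. It is complete, and comparable to $e^{-\kappa(\lambda|\mu)}$ for some $\kappa>0$ \cite{BS}. Each $g\in\Gamma$ acts as a bilipschitz map, with a constant depending only on $d(o,go)$. Given $\lambda_*\in\EL(S)$, we say that a statement holds for all $u$ \emph{close to} $\lambda_*$ if it holds as soon as $(u|\lambda_*)$ is large enough.

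A \emph{domain} is a connected essential subsurface which is not a pair of pants, taken up to isotopy. It is \emph{proper} if it is not $S$. An annular domain is identified with its core curve. For a domain $W$ we have the curve graph $\C(W)$, the subsurface projection $\pi_W$ and the distance $d_W(u,v)=\operatorname{diam}(\pi_W(u)\cup\pi_W(v))$, as in \cite{MM2}. A curve \emph{cuts} $W$ if its projection is non-empty, and \emph{misses} $W$ otherwise. Ending laminations have projections to all proper domains \cite{Min}. For $g\in\Gamma$ we put $\pi_W(g)=\pi_W(gm)$.

The following theorem collects the known results that we shall use.

\begin{theorem}\label{known}
{\rm (I) (\cite[Theorem 0.1]{Gab1})} The space $\EL(S)$ is path connected.

{\rm (II) (\cite{MM2,Min}; see \cite[\S2]{RS})} Projections of multicurves, markings and ending laminations have diameter $O(1)$. Any two distinct points $u,v$ of $\C(S)\cup\EL(S)$ are joined by a geodesic. If all its vertices cut the proper domain $W$, then $d_W(u,v)=O(1)$.

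{\rm (III) (\cite[Theorems 6.10 and 6.12]{MM2})} For every large threshold, $d_\Gamma(g,h)$ agrees, up to additive and multiplicative constants, with the sum of those $d_W(g,h)$ that exceed the threshold. In particular, a bound on $d_\Gamma(g,h)$ is equivalent to a common bound on all the $d_W(g,h)$. Moreover, $g$ and $h$ are joined by an edge path $(g_j)$ of length at most $O(1)\,d_\Gamma(g,h)$ such that every $g_jo$ is at distance $O(1)$ from a geodesic $[go,ho]$. We call it a hierarchy path.

{\rm (IV) (\cite[\S4, Theorem 4.3]{BKMM})} Call a tuple $(z_W)$, with $z_W\in\C(W)$ for each domain $W$, $k$-consistent if
\begin{align*}
\min\{d_W(z_W,\partial V),\,d_V(z_V,\partial W)\}&\le k\quad\text{whenever $V$ and $W$ overlap},\\
\min\{d_W(z_W,\partial V),\,d_V(z_V,z_W)\}&\le k\quad\text{whenever $V\subsetneq W$}.
\end{align*}
The projections of an element of $\Gamma$ are $O(1)$-consistent. Conversely, for each $k$-consistent tuple there is $g\in\Gamma$ such that all the $d_W(g,z_W)$ are bounded in terms of $k$.

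{\rm (V) (\cite{Iva,Kor,Luo,Sha})} If $\xi(S)=\xi(S')$, then every injective simplicial map $\C(S)\to\C(S')$ is an isomorphism. We have $\C(S_{1,2})\cong\C(S_{0,5})$ and $\C(S_{2,0})\cong\C(S_{0,6})$. If neither surface is $S_{1,2}$ or $S_{2,0}$, every isomorphism is induced by a homeomorphism, which is unique up to isotopy. In all cases the image of $\Gamma$ has finite index in $\operatorname{Aut}\C(S)$. Hence a filling set of curves has finite pointwise stabilizer in $\operatorname{Aut}\C(S)$.

{\rm (VI) (\cite[Theorem 1.1]{AL})} Each finite subset of $\C(S_{0,5})$ lies in a finite subgraph $X$ such that every injective simplicial map $X\to\C(S_{0,5})$ extends to an automorphism.
\end{theorem}

We refer to these statements by their roman numerals.

\begin{lemma}\label{bgi}
There is a constant $B$ with the following property. Let $W$ be a proper domain, let $c$ be a curve that misses $W$, and let $u,v\in\Gamma\cup\EL(S)$.
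\begin{enumerate}
\item If $d_W(u,v)>B$, then $(c|u)\ge (u|v)-B$. In particular, $(u|v)\le d(o,c)+B$.
\item If $d_W(1,u)>B$, then $(c|u)\ge d(o,c)-B$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $d_W(u,v)$ is large, then by (II) a geodesic from $u$ to $v$ has a vertex that misses $W$. This vertex is within distance $2$ of $c$, so $(u|v)_c=O(1)$. Now (1) follows from (\ref{base}) and $(c|v)\le d(o,c)$, and (2) follows from (\ref{base}) with $v=o$.
\end{proof}

For a multicurve $Q$, let $F_Q\cong\mathbb Z^{|Q|}$ be the group generated by the Dehn twists $T_b$, $b\in Q$. If $g=\prod T_b^{n_b}$, then $d_b(1,g)=|n_b|$ up to a bounded error for $b\in Q$, and all the other $d_W(1,g)$ are bounded in terms of $Q$. So $F_Q$ is undistorted in $\Gamma$.

\begin{definition}
A \emph{hinge over} $W$ is a pair $x=(W,z)$, where $W$ is an annulus or a domain of complexity one and $z\in\partial\C(W)$. Over a curve $a$ there are exactly two hinges, called \emph{twist hinges}. If $x$ is one of them, $\bar x$ is the other, and $T_x$ is the element of $\{T_a,T_a^{-1}\}$ such that $\pi_a(T_x^n)\to x$ as $n\to+\infty$.
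\end{definition}

Let $W_1,\dots,W_\xi$ be distinct and pairwise disjoint domains. Choosing a curve in each of them gives a pants decomposition. Hence every $W_i$ is an annulus or has complexity one, and
\begin{equation}\label{bdry}
\text{each essential boundary curve of a $W_i$ is one of the annuli $W_j$.}
\end{equation}
In the marking graph of $W_i$, which for an annulus means $\C(W_i)$, take a hierarchy ray $\gamma_i$ whose projection to $\C(W_i)$ converges to a boundary point $z_i$. The product of these rays gives a quasi-isometric embedding $q:[0,\infty)^\xi\to\Gamma$, called a \emph{standard orthant} \cite{BHS}. Up to an error independent of $W$ and $t$, the projection $\pi_W(q(t))$ equals $\pi_W(\gamma_i(t_i))$ if $W\subset W_i$, and equals $\pi_W(q(0))$ if $W$ lies in no $W_i$. A \emph{face} is obtained by setting some of the coordinates equal to $0$. Its \emph{type} is the set of hinges $(W_i,z_i)$ that correspond to the remaining coordinates.

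\begin{theorem}[{\cite{BM}, \cite[Theorem A]{BHS}}]\label{flats}
If $\mathbb Z^n$ embeds quasi-isometrically in $\Gamma$, then $n\le\xi$. If $n=\xi$, the image is at finite Hausdorff distance from a finite union of standard orthants.
\end{theorem}

The next lemma is a form of the description of coarse intersections in \cite{BHS}.

\begin{lemma}\label{faces}
\begin{enumerate}
\item Two faces of the same type $\sigma$ are at finite Hausdorff distance. We denote any of them by $O(\sigma)$.
\item The set $\pi_W(O(\sigma))$ is bounded unless $\sigma$ contains a hinge $(W,z)$. In that case $z$ is its only accumulation point at infinity.
\item The intersection of bounded neighbourhoods of $O(\sigma)$ and $O(\sigma')$ lies in a bounded neighbourhood of $O(\sigma\cap\sigma')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The marking graph of $W_i$ is quasi-isometric to a line or to the tree dual to the Farey tessellation, and $z_i$ determines one of its ends. So $z_i$ determines $\gamma_i$ up to finite Hausdorff distance, and (1) follows from (III). In (2), only the case of an annulus $W$ properly contained in some $W_i$ needs an argument. In that case the projection of $\gamma_i$ to $\C(W_i)$ converges to $z_i$, so the bounded geodesic image theorem (II) in $\C(W_i)$ shows that $\pi_W(\gamma_i)$ is bounded. For (3), suppose that $q(t)\in O(\sigma)$ is within a given distance of $O(\sigma')$ and that $(W_i,z_i)\in\sigma-\sigma'$. By (2), $\pi_{W_i}(O(\sigma'))$ does not accumulate at $z_i$. Therefore $t_i$ is bounded.
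\end{proof}

A subset $E\subset\Gamma$ is \emph{polyhedral} if it is at finite Hausdorff distance from a finite union of faces $O(\sigma_j)$. By Lemma \ref{faces}, the types $\sigma$ for which $O(\sigma)$ lies in a bounded neighbourhood of $E$ are exactly the subsets of the $\sigma_j$. They form a finite simplicial complex $\K(E)$. Its vertices are the hinges $(W,z)$ such that $\pi_W(E)$ accumulates at $z$. Note that for a twist hinge $x$, the set $\{T_x^n:n\ge0\}$ is at finite Hausdorff distance from $O(\{x\})$.

\section{On chains in $\EL(S)$}\label{s:chains}

For an integer $R\ge1$, let $\B_R$ be the closed ball of radius $R$ about $o$ in $\C(S)$. We set
\[
\Gamma_R=\{g\in\Gamma: go\in\B_R\},\qquad
\I_R=\{\text{proper domains missed by some curve of }\B_R\}.
\]
Every proper domain belongs to $\I_R$ for all large $R$. If a proper domain $W$ is not in $\I_R$, then each curve of $\B_R$ cuts it. Applying (II) to geodesics issuing from $o$, we get in this case
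\begin{equation}\label{outside}
d_W(1,c)=O(1)\ \text{ for } c\in\B_R,\qquad d_W(1,g)=O(1)\ \text{ for } g\in\Gamma_R .
\end{equation}
The first lemma associates to a lamination a mapping class that records its projections down to depth $R$.

\begin{lemma}\label{trunc}
There are a constant $K$ and, for each $R$, a map $\tau_R:\EL(S)\to\Gamma_{R+K}$ such that for all $\lambda$:
\begin{enumerate}
\item $d_W(\tau_R(\lambda),\lambda)\le K$ if $W\in\I_R$;
\item $d_W(\tau_R(\lambda),1)\le K$ if $W$ is proper and $W\notin\I_R$;
\item $(\tau_R(\lambda)|\lambda)\ge R-K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $g\in\Gamma$ with $(g|\lambda)>R+B$, and let $v$ be the vertex at distance $R$ from $o$ on a geodesic $[o,go]$. Then $(v|\lambda)\ge R-O(1)$, and Lemma \ref{bgi}(1) gives $d_W(g,\lambda)\le B$ for $W\in\I_R$. Put $z_S=v$. Choose $z_W\in\pi_W(g)$ for $W\in\I_R$, and $z_W\in\pi_W(1)$ for the other proper domains. By (IV) it is enough to check that this tuple is $O(1)$-consistent.

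For two domains that are both in $\I_R$, or both proper and outside $\I_R$, the conditions hold because the two coordinates come from one marking.

Let $V\in\I_R$, and let $W\notin\I_R$ be proper. Take $c\in\B_R$ missing $V$. Since $c$ cuts $W$, the domain $W$ is not contained in $V$. If $V$ overlaps $W$ or lies in $W$, then $c$ and $\partial V$ are disjoint and both cut $W$. So $d_W(z_W,\partial V)=O(1)$ by (\ref{outside}), as required.

There remain the pairs $V\subsetneq S$. If $V\notin\I_R$, then $d_V(z_V,v)=O(1)$ by (\ref{outside}). Let $V\in\I_R$. If every vertex of $[v,go]$ cuts $V$, then $d_V(z_V,v)=O(1)$ by (II). If a vertex $w$ of $[v,go]$ misses $V$, then $w$ is within distance $2$ of $\B_R$. Hence $d(v,w)\le2$ and $d_S(v,\partial V)=O(1)$.
\end{proof}

An \emph{$\varepsilon$-chain of length $n$} is a sequence of $n+1$ points in which consecutive points are at distance at most $\varepsilon$. In a compact connected metric space, any two points are joined by an $\varepsilon$-chain whose length is bounded in terms of $\varepsilon$. Parts (1) and (3) of the next proposition compare lengths of chains in $\EL(S)$ with distances in $\Gamma$.

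\begin{proposition}\label{chains}
\begin{enumerate}
\item If $(\lambda|\mu)>R+B$, then $d_\Gamma(\tau_R(\lambda),\tau_R(\mu))$ is bounded in terms of $R$.
\item If $A\subset\EL(S)$ is compact, $\lambda\in A$ and $g\in\Gamma_R$, then $d_\Gamma(\tau_R(g\lambda),g)$ is bounded in terms of $R$ and $A$.
\item For each $\varepsilon>0$ and each sufficiently large $R$, there is $L$ such that any $\lambda,\mu\in\EL(S)$ are joined by an $\varepsilon$-chain of length at most
\[
L\,d_\Gamma(\tau_R(\lambda),\tau_R(\mu))+L .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemmas \ref{bgi}(1) and \ref{trunc}, the two elements have projections at distance $O(1)$ in each proper domain. Both lie in $\Gamma_{R+K}$, and (III) applies.

(2) By (1) and compactness, $\tau_{2R}(A)$ is bounded. So $d_V(1,\lambda)$ is bounded uniformly over $\lambda\in A$ and $V\in\I_{2R}$. If $W\in\I_R$, then $g^{-1}W\in\I_{2R}$, so $d_W(g,g\lambda)$ is uniformly bounded, and therefore so is $d_W(g,\tau_R(g\lambda))$. For the other proper domains, use (\ref{outside}) and Lemma \ref{trunc}(2). As both elements lie in $\Gamma_{R+K}$, we conclude by (III).

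(3) Fix distinct points $\lambda_1,\lambda_2\in\EL(S)$. By (I) there is a compact connected set $A$ that contains $\lambda_1$, $\lambda_2$ and all the $s\lambda_1$ with $s$ a generator of $\Gamma$. Let $g=\tau_R(\lambda)$. Since $(g\lambda_1|g\lambda_2)_{go}=(\lambda_1|\lambda_2)$, hyperbolicity shows that $(g\lambda_i|o)_{go}$ is bounded, independently of $R$ and $\lambda$, for some $i\in\{1,2\}$. For this $i$, the product $(g\lambda_i|g)$ is at least $d(o,go)$ minus a constant. By Lemma \ref{trunc}(3), $(g\lambda_i|\lambda)$ is at least $R$ minus a constant. Thus, once $R$ is large, every $\lambda$ is within $\varepsilon$ of $\tau_R(\lambda)A$.

Join $\tau_R(\lambda)$ to $\tau_R(\mu)$ by a hierarchy path $(g_j)$. It stays in $\Gamma_{R+O(1)}$, so the $g_j$ are uniformly Lipschitz. Hence any two points of $g_jA$ are joined by an $\varepsilon$-chain whose length is bounded in terms of $R$ and $\varepsilon$. The sets $g_jA$ and $g_{j+1}A$ both contain $g_{j+1}\lambda_1$, and the chains can be concatenated.
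\end{proof}

\section{On the action of a uniform homeomorphism}\label{s:action}

In this section $f:U\to U'$ is a uniform homeomorphism between open subsets of $\EL(S)$ and $\EL(S')$. We fix $\lambda_*\in U$ and put $\lambda'_*=f(\lambda_*)$. Everything proved for $f$ at $\lambda_*$ holds equally for $f^{-1}$ at $\lambda'_*$. The stabilizer of a curve $a$ in $\Gamma$ is denoted by $G_a$, and is given the metric $d_\Gamma$.

\begin{proposition}\label{embed}
Let $a$ be a curve close to $\lambda_*$. For each $\lambda\in\EL(S)$, we have $g\lambda\in U$ for all but finitely many $g\in G_a$. For every sufficiently large $R'$, the map
\[
\Phi:G_a\to\Gamma',\qquad \Phi(g)=\tau'_{R'}(f(g\lambda)),
\]
defined arbitrarily on the finitely many other elements, has the following properties.
\begin{enumerate}
\item It is a quasi-isometric embedding. Changing $\lambda$ changes it by a bounded amount.
\item Suppose that $g_n\to\infty$ in $G_a$, that $\mu_n\in\EL(S')$, and that $\tau'_{R'}(\mu_n)$ stays at bounded distance from $\Phi(g_n)$. Then $\mu_n\in U'$ for large $n$, and $d_b(g_n,f^{-1}(\mu_n))$ is bounded for each curve $b$ with $d(a,b)\le1$.
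\end{enumerate}
\end{proposition}

\begin{proof}
Choose an open neighbourhood $\Omega\subset U$ of $\lambda_*$ such that $f(\Omega)$ is at positive distance from $\EL(S')-U'$, and put $Z=\EL(S)-\Omega$. Choose $k\ge1$ such that every curve is within $k$ of the orbit $\Gamma o$. Choose $R>k$ such that hierarchy paths between elements of $\Gamma_{2k}$ stay in $\Gamma_R$.

The products $(\zeta|\lambda_*)$, $\zeta\in Z$, are bounded above. By hyperbolicity, for curves $c$ close to $\lambda_*$ the products $(c|\zeta)$ are bounded above independently of $c$ and $\zeta$. By (\ref{base}), $(\zeta_1|\zeta_2)_c\to\infty$ as $c\to\lambda_*$, uniformly for $\zeta_1,\zeta_2\in Z$. So if $a$ is close to $\lambda_*$ and $h\in\Gamma$ satisfies $d(ho,a)\le k$, then
\[
(\zeta_1|\zeta_2)_{ho}>R+B\quad\text{for all }\zeta_1,\zeta_2\in Z .
\]
The assertions are unchanged if we replace $f$, $a$, $\lambda$ and $g$ by $f\circ h$, $h^{-1}a$, $h^{-1}\lambda$ and $h^{-1}gh$. We may thus assume that $h=1$. Then $G_a\subset\Gamma_{2k}$, and $\tau_R(Z)$ is bounded by Proposition \ref{chains}(1).

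\emph{The upper bound.} Let $A$ be a compact connected set containing $\lambda$ and its images under the generators. If $g\in\Gamma_R$ and $gA$ meets $Z$, then by Proposition \ref{chains}(2) the element $g$ is at bounded distance from $\tau_R(Z)$. Hence $gA\subset\Omega$ for all but finitely many $g\in\Gamma_R$. For these $g$, the maps $f\circ g$ have a common modulus of continuity on $A$. So for every $\varepsilon>0$, any two points of $f(gA)$ are joined by an $\varepsilon$-chain of length bounded independently of $g$. By Proposition \ref{chains}(1), the sets $\tau'_{R'}(f(gA))$ have uniformly bounded diameter. The formula for $\Phi$ therefore defines a map on $\Gamma_R$ which sends adjacent elements to elements at uniformly bounded distance; the finitely many exceptional edges do not affect this. Using hierarchy paths, we see that $\Phi$ is coarsely Lipschitz on $G_a$. Enlarging $A$ so that it contains a second given point proves the statement about changing $\lambda$.

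\emph{The lower bound.} Define $\Psi:\EL(S')\to\Gamma$ by
\[
\Psi(\mu)=\tau_R(f^{-1}(\mu))\ \text{ if }\mu\in f(\Omega),\qquad \Psi(\mu)=1\ \text{ otherwise.}
\]
Since $\tau_R(Z)$ is bounded, $\Psi$ is at bounded distance from $\tau_R\circ f^{-1}$ on the whole of $U'$. Take $\varepsilon$ smaller than the distance from $f(\Omega)$ to $\EL(S')-U'$. Take it also so small that two points of $U'$ at distance at most $\varepsilon$ have preimages with Gromov product greater than $R+B$. Two points of $\EL(S')$ at distance at most $\varepsilon$ either both lie outside $f(\Omega)$ or both lie in $U'$. In either case their images under $\Psi$ are at uniformly bounded distance, by Proposition \ref{chains}(1). Now Proposition \ref{chains}(3), applied to $S'$, gives for each large $R'$ a constant $L$ such that
\begin{equation}\label{left}
d_\Gamma(\Psi(\mu),\Psi(\nu))\le L\,d_{\Gamma'}(\tau'_{R'}(\mu),\tau'_{R'}(\nu))+L
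\qquad(\mu,\nu\in\EL(S')).
\end{equation}
For all but finitely many $g\in G_a$, the element $\Psi(f(g\lambda))=\tau_R(g\lambda)$ is at uniformly bounded distance from $g$, by Proposition \ref{chains}(2). Together with (\ref{left}), this completes the proof of (1).

In the situation of (2), the same estimates show that $\Psi(\mu_n)$ stays at bounded distance from $g_n$. Since $g_n\to\infty$, for large $n$ we have $\mu_n\in f(\Omega)$ and $\Psi(\mu_n)=\tau_R(f^{-1}(\mu_n))$. The annulus $b$ belongs to $\I_R$ because $d(o,b)\le k+1$. Lemma \ref{trunc}(1) gives the conclusion.
\end{proof}

The group $G_a$ contains an undistorted $\mathbb Z^{\xi(S)}$. By Theorem \ref{flats}, $\xi(S)\le\xi(S')$, and by symmetry
\[
\xi(S)=\xi(S')=\xi .
\]
When we deal with a multicurve $Q$ close to $\lambda_*$, we take $R'$ large enough for each of its curves. The maps $\Phi$ for these curves are then given by one formula.

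\begin{lemma}\label{KQ}
Let $Q$ be a multicurve close to $\lambda_*$. Then $\Phi(F_Q)$ is polyhedral, and the complex $\K_Q=\K(\Phi(F_Q))$ has the following properties.
\begin{enumerate}
\item Each simplex has at most $|Q|$ vertices.
\item If a simplex $\sigma$ contains a hinge over a non-annular domain $W$, and $b$ is an essential boundary curve of $W$, then $\sigma\cup\{y\}\in\K_Q$ for some twist hinge $y$ over $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose pants decompositions $P_1,P_2,P_3$ with $P_i\cap P_j=Q$ for $i\ne j$; they are all equal to $Q$ if $|Q|=\xi$. The groups $F_{P_i}$ lie in $G_a$ for $a\in Q$. By Theorem \ref{flats}, each $\Phi(F_{P_i})$ is polyhedral, and each maximal simplex of $\K_{P_i}$ is the type of a standard orthant.

An element of $F_{P_i}$ within a given distance of $F_{P_j}$ has bounded exponents at the curves of $P_i-Q$, so it lies at bounded distance from $F_Q$. Since $\Phi$ is a quasi-isometric embedding, Lemma \ref{faces}(3) shows that $\Phi(F_Q)$ is polyhedral and that
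\[
\K_Q=\K_{P_i}\cap\K_{P_j}\qquad(i\neq j).
\]
If $\sigma\in\K_Q$, then $O(\sigma)$ embeds quasi-isometrically in $\mathbb Z^{|Q|}$, and a comparison of growth gives (1). For (2), extend $\sigma$ to a maximal simplex in each of the three complexes $\K_{P_i}$. By (\ref{bdry}), each of these three simplices contains a twist hinge over $b$. There are only two such hinges, so two of the simplices contain the same one.
\end{proof}

\begin{lemma}\label{theta}
For each twist hinge $x$ over a curve close to $\lambda_*$, there is a unique twist hinge $\theta(x)$, over a curve $a'$ of $S'$, such that for every $\lambda\in\EL(S)$, as $n\to+\infty$,
\begin{enumerate}
\item $\pi_{a'}(f(T_x^n\lambda))\to\theta(x)$;
\item $\pi_W(f(T_x^n\lambda))$ stays bounded for each proper domain $W\ne a'$.
\end{enumerate}
For all large $R'$, the ray $\{\Phi(T_x^n):n\ge0\}$ is at finite Hausdorff distance from $O(\{\theta(x)\})$. In particular, $\theta(\bar x)\neq\theta(x)$.
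\end{lemma}

\begin{proof}
Let $x$ lie over $a$. By Lemma \ref{KQ}, $\K_{\{a\}}$ is a finite set of vertices, and all of them are twist hinges. The corresponding rays diverge from each other by Lemma \ref{faces}(3). Hence the quasi-geodesic ray $\Phi(T_x^n)$ is at finite Hausdorff distance from exactly one of them, say $O(\{x'\})$, with $x'$ over $a'$. By Proposition \ref{embed}(1), $x'$ does not depend on $\lambda$.

By Lemmas \ref{trunc} and \ref{faces}(2), we have $a'\in\I'_{R'}$, assertion (1) holds for $x'$, and (2) holds for $W\in\I'_{R'}$. Because of (1), a larger $R'$ gives the same hinge $x'$. Letting $R'$ grow, we obtain (2) for all $W$.
\end{proof}

We denote by $\theta'$ the map that Lemma \ref{theta} associates to $f^{-1}$. A twist hinge is said to be close to $\lambda_*$ if the curve under it is.

\begin{lemma}\label{inverse}
Let $Q$ be a multicurve close to $\lambda_*$ and let $x'$ be a twist hinge which is a vertex of $\K_Q$. Then $x'$ tends to $\lambda'_*$ as $Q$ tends to $\lambda_*$, the hinge $x=\theta'(x')$ lies over a curve of $Q$, and $\theta(x)=x'$.
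\end{lemma}

\begin{proof}
Let $x'$ lie over $a'$. By Lemma \ref{trunc}, $x'$ is a vertex of $\K_Q$ if and only if $a'\in\I'_{R'}$ and $\pi_{a'}(f(F_Q\lambda))$ accumulates at $x'$. So $x'$ remains a vertex when $R'$ is increased, and we may assume that all powers of $T_{x'}$ lie in $\Gamma'_{R'}$. Choose $g_n\in F_Q$ with $\Phi(g_n)$ at bounded distance from $T_{x'}^n$. Then $g_n\to\infty$.

For each large $n$ there is $b\in Q$ with $d_b(1,g_n\lambda)>B$. By Lemma \ref{bgi}(2), the Gromov product of $g_n\lambda$ with $\lambda_*$ is at least $(b|\lambda_*)-O(1)$. By continuity, the points $f(g_n\lambda)$, for $n$ large, lie in a neighbourhood of $\lambda'_*$ which shrinks to $\lambda_*'$ as $Q\to\lambda_*$. Their projections to $a'$ are unbounded, so Lemma \ref{bgi}(1) shows that $a'$ tends to $\lambda'_*$. In particular, $x=\theta'(x')$ is defined.

Fix $\mu\in\EL(S')$ and put $\mu_n=T_{x'}^n\mu$. By Proposition \ref{chains}(2), $\tau'_{R'}(\mu_n)$ stays at bounded distance from $T_{x'}^n$, hence from $\Phi(g_n)$. By Proposition \ref{embed}(2), $d_b(g_n,f^{-1}(\mu_n))$ is bounded for each $b\in Q$. Now apply Lemma \ref{theta} to $f^{-1}$. It shows that the exponent of $T_b$ in $g_n$ is bounded unless $x$ lies over $b$, in which case $\pi_b(g_n)\to x$. Since $g_n\to\infty$, the hinge $x$ does lie over a curve of $Q$, and $g_n$ is at bounded distance from $T_x^{k_n}$ with $k_n\to+\infty$. Therefore $\Phi(T_x^{k_n})$ stays at bounded distance from $T_{x'}^n$, which means that $\theta(x)=x'$.
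\end{proof}

Take for $Q$ a single curve, and recall that $\theta(x)\ne\theta(\bar x)$. We find that $\theta(x)\to\lambda'_*$ as $x\to\lambda_*$, and that $\theta'\circ\theta$ is the identity close to $\lambda_*$. Symmetrically, $\theta\circ\theta'$ is the identity close to $\lambda'_*$.

\begin{lemma}\label{disjoint}
Let $x$ and $y$ be twist hinges over distinct disjoint curves close to $\lambda_*$. Then the curves under $\theta(x)$ and $\theta(y)$ are disjoint or equal.
\end{lemma}

\begin{proof}
Let $Q$ consist of the two curves. By Lemma \ref{KQ}(1), $\K_Q$ is a graph. By Lemmas \ref{theta} and \ref{inverse}, the twist hinges among its vertices are exactly $\theta(x)$, $\theta(\bar x)$, $\theta(y)$ and $\theta(\bar y)$. By Lemma \ref{KQ}, the neighbours of any other vertex are twist hinges that all lie over one curve.

\emph{Claim: $\theta(x)$ and $\theta(y)$ are joined in $\K_Q$ by an edge path that avoids $\theta(\bar x)$ and $\theta(\bar y)$.}

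Let $h_0,\dots,h_{2n}$ be the lattice path in $F_Q\cong\mathbb Z^2$ which goes straight from $T_x^n$ to $T_x^nT_y^n$, and then straight to $T_y^n$. Its distance from the rays $\{T_{\bar x}^j\}_{j\geq 0}$ and $\{T_{\bar y}^j\}_{j\geq 0}$ tends to infinity with $n$. So the distance from its image under $\Phi$ to $O(\{\theta(\bar x)\})\cup O(\{\theta(\bar y)\})$ also tends to infinity.

Choose $\sigma_j\in\K_Q$ such that $\Phi(h_j)$ is at a distance from $O(\sigma_j)$ that is bounded independently of $j$ and $n$, with $\sigma_0=\{\theta(x)\}$ and $\sigma_{2n}=\{\theta(y)\}$. By Lemma \ref{faces}(3), the distance from $\Phi(h_j)$ to $O(\sigma_j\cap\sigma_{j+1})$ is bounded in the same way. Hence, for $n$ large, $\sigma_j\cap\sigma_{j+1}$ is not $\emptyset$, $\{\theta(\bar x)\}$ or $\{\theta(\bar y)\}$. So whenever $\sigma_j\ne\sigma_{j+1}$, these two simplices meet in a single vertex, which is different from $\theta(\bar x)$ and $\theta(\bar y)$. Two successive vertices obtained in this way lie in a common simplex. They form the required path, and the claim is proved.

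Take a shortest path as in the claim. Its interior vertices are not twist hinges, so no two of them are adjacent. If there is no interior vertex, then $\theta(x)$ and $\theta(y)$ span a simplex and lie over disjoint curves. If there is one, then $\theta(x)$ and $\theta(y)$ are its neighbours and lie over the same curve.
\end{proof}

\begin{proposition}\label{curves}
There is an injective simplicial map $f_*$ from the subgraph of $\C(S)$ spanned by the curves close to $\lambda_*$ into $\C(S')$ such that, for each such curve $a$ and each $\lambda\in\EL(S)$,
\[
d_{f_*(a)}(1,f(T_a^n\lambda))\to\infty\quad\text{as }n\to\infty .
\]
\end{proposition}

\begin{proof}
Let $x$ and $\bar x$ be the hinges over $a$, and let $b_+$ and $b_-$ be the curves under $\theta(x)$ and $\theta(\bar x)$. Suppose that $b_+\neq b_-$. Since $\xi\ge2$, the curve $b_-$ cuts a component of $S'-b_+$ of positive complexity. So there are infinitely many curves $c\neq b_+$ which are disjoint from $b_+$ and cross $b_-$. For each of them choose a hinge $y_c$ over $c$.

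By Lemma \ref{disjoint} for $f^{-1}$, applied to $y_c$ and $\theta(x)$, the curve under $\theta'(y_c)$ is disjoint from $a$ or equal to $a$. Since $\theta'$ is injective, it is different from $a$ for some $c$. For this $c$, apply Lemma \ref{disjoint} for $f$ to $\theta'(y_c)$ and $\bar x$. It shows that $c$ does not cross $b_-$, a contradiction.

We can therefore put $f_*(a)=b_+=b_-$. The two hinges over $f_*(a)$ are $\theta(x)$ and $\theta(\bar x)$, and $\theta$ is injective, so $f_*$ is injective. It is simplicial by Lemma \ref{disjoint}. The displayed property is Lemma \ref{theta}(1).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

The map $f_*$ is defined only on part of the curve graph, and the two surfaces are not yet known to be related. The following lemma deals with both points.

\begin{lemma}\label{balls}
Assume that $\xi(S)=\xi(S')$, and let $Y$ be a finite set of curves of $S$. There is $r$ such that $Y\subset\B_r$ and every injective simplicial map $\B_r\to\C(S')$ agrees on $Y$ with an isomorphism $\C(S)\to\C(S')$.
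\end{lemma}

\begin{proof}
If $\xi=2$, both graphs are isomorphic to $\C(S_{0,5})$ and the lemma follows from (VI). Let $\xi\ge3$, and suppose that $\psi_k:\B_k\to\C(S')$ are counterexamples, with $k\to\infty$. We are free to pass to subsequences and to compose each $\psi_k$ with an element of $\Gamma'$. Call a domain $X$ of complexity two \emph{special} if it is a component of the complement of a multicurve $Q$ with $\xi-2$ curves.

\emph{Claim 1: If $X$ is special and $k$ is large, then $\psi_k$ restricts to an isomorphism $\C(X)\to\C(X_k')$, where $X'_k$ is a component of $S'-\psi_k(Q)$.}

As $Q$ is not empty, $\B_k$ contains $Q$ and $\C(X)$ for large $k$. The link of $\psi_k(Q)$ is either the curve graph of a domain of complexity two or a bipartite graph. The second case is impossible, since $\C(X)$ contains a pentagon. The claim now follows from (V).

Let $\mathcal F$ be the set of curves $c$ for which $\psi_k(c)$ takes finitely many values. Call a pants decomposition $P=\{a_1,\dots,a_\xi\}$ \emph{good} if $P\subset\mathcal F$ and if, for each $i$, some curve $b_i\in\mathcal F$ crosses $a_i$ and no other curve of $P$.

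\emph{Claim 2: We may assume that some pants decomposition is good.}

Choose any $P$ and any curves $b_i$ in this position. Two of the curves $a_i,b_j$ which cross lie in a common special domain $X$. By (V), up to homeomorphism of the target there are only finitely many isomorphisms from $\C(X)$ to the curve graph of a surface of complexity two. So Claim 1 shows that all the intersection numbers between the curves $\psi_k(a_i)$ and $\psi_k(b_j)$, and between the curves $\psi_k(b_i)$ and $\psi_k(b_j)$, are bounded. Such systems of curves fall into finitely many $\Gamma'$-orbits, which proves the claim.

\emph{Claim 3: If $P$ is good and $P^*$ is obtained from $P$ by replacing one curve $a_i$, then $P^*$ is good.}

Say that $j\ne i$ is adjacent to $i$ if $a_i$ and $a_j$ lie in the same component $X$ of the complement of $P-\{a_i,a_j\}$. Then $X$ is special and is filled by $a_i,a_j,b_i,b_j$. The domains $X'_k$ of Claim 1 take finitely many values, and so do the images of these four curves. By the last assertion of (V), the restrictions of the $\psi_k$ to $\C(X)$ take finitely many values. Thus all the curves of $X$ belong to $\mathcal F$. Some $j$ is adjacent to $i$, so the new curve of $P^*$ is in $\mathcal F$, and $a_i$ serves as its transversal. For $j$ adjacent to $i$, a new transversal to $a_j$ can be chosen in the corresponding $X$. For the other $j$ we keep $b_j$. This proves the claim.

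The pants graph is connected \cite{HT}, so every curve belongs to $\mathcal F$. By a diagonal argument, a subsequence of $(\psi_k)$ is eventually constant on each curve. Its limit is an injective simplicial map $\C(S)\to\C(S')$, hence an isomorphism by (V). It agrees with $\psi_k$ on $Y$ for large $k$ in the subsequence, a contradiction.
\end{proof}

We can now prove the theorem. Let $\lambda_*\in U$. After shrinking $U$ we may assume that $f$ is uniform, so that \S\ref{s:action} applies.

We first show that $f_*$ agrees with a single isomorphism close to $\lambda_*$. By (V) there is a finite set $Y_0$ of curves whose pointwise stabilizer in $\operatorname{Aut}\C(S)$ is trivial. We enlarge it so that it meets every $\Gamma$-orbit of curves. Let $Y$ be the union of $Y_0$ and of its images under the generators of $\Gamma$, and let $r$ be given by Lemma \ref{balls}. If $go$ is close to $\lambda_*$, then $f_*$ is defined on $g\B_r$. Applying Lemma \ref{balls} to $f_*\circ g$, we obtain an isomorphism $\psi_g:\C(S)\to\C(S')$ that agrees with $f_*$ on $gY$. If $s$ is a generator and $\psi_{gs}$ is also defined, then $\psi_g$ and $\psi_{gs}$ agree on $gsY_0$, so they are equal.

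Along a hierarchy path $(g_j)$ from $g$ to $h$, hyperbolicity gives
\[
(g_j|\lambda_*)\ge\min\{(g|\lambda_*),(h|\lambda_*)\}-O(1).
\]
It follows that $\psi_g$ is one and the same isomorphism $\psi$ for all $g$ sufficiently close to $\lambda_*$. Each curve belongs to some $gY_0$, and is then at bounded distance from $go$. Hence $f_*(a)=\psi(a)$ for all curves $a$ close to $\lambda_*$.

Next we show that $f(\lambda)=\psi(\lambda)$ for all $\lambda\in\EL(S)$ close to $\lambda_*$. Choose curves $a_k$ converging to $\lambda$. For large $k$ we have $f_*(a_k)=\psi(a_k)$. By Proposition \ref{curves}, we can choose $n_k$ so large that $\mu_k=T_{a_k}^{n_k}\lambda$ belongs to $U$ and satisfies
\[
d_{a_k}(1,\mu_k)>B,\qquad d_{\psi(a_k)}(1,f(\mu_k))>B' .
\]
By Lemma \ref{bgi}(2), both $(a_k|\mu_k)$ and $(\psi(a_k)|f(\mu_k))$ tend to infinity. Therefore $\mu_k\to\lambda$ and $f(\mu_k)\to\psi(\lambda)$. Since $f$ is continuous, $f(\lambda)=\psi(\lambda)$. This is the first assertion of the theorem.

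For the second, we show that an automorphism $\psi$ of $\C(S)$ which fixes a non-empty open set $U\subset\EL(S)$ pointwise is trivial. By (V) we may assume that $S$ is not $S_{1,2}$ or $S_{2,0}$, and that $\psi$ is induced by a homeomorphism. Let $a$ be a curve close to a point of $U$ and let $\lambda\in\EL(S)$. By Proposition \ref{embed} for the identity map, $T_a^n\lambda\in U$ for large $n$. The projections of the sequence $T_a^n\lambda$ are unbounded in the annulus $a$ and, by Proposition \ref{chains}(2), in no other annulus. Since $\psi$ fixes the terms of this sequence for large $n$, we get $\psi(a)=a$. So $\psi$ fixes some $gY_0$ pointwise and is trivial.

Consequently, the isomorphism that induces $f$ near a point of $U$ is unique, and it is locally constant as a function of that point. If $U$ is connected, it is constant. Theorem \ref{main} follows. \qed

\section{Proofs of the corollaries}\label{s:cor}

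An isomorphism of curve graphs induces a bilipschitz map of the boundaries. Corollary \ref{global} thus follows from Theorem \ref{main}, (I) and (V).

For Corollary \ref{sbe}, write $|c|$ for the distance from a vertex $c$ to the base vertex. A map $F$ between the vertex sets of curve graphs is \emph{sublinearly Lipschitz} if
\[
d(Fb,Fc)\le L\,d(b,c)+u(|b|+|c|)
\]
for some constant $L$ and some non-decreasing function $u$ with $u(t)/t\to0$ as $t\to\infty$. Two maps $F_1,F_2$ are \emph{sublinearly close} if $d(F_1c,F_2c)\le u(|c|)$ for some such $u$. A \emph{sublinear bilipschitz equivalence} is a sublinearly Lipschitz map $F$ for which there is a sublinearly Lipschitz map $G$ with $GF$ and $FG$ sublinearly close to the identities. The H\"older extension in the proof below is due to Cornulier \cite{Cor}. We include the argument because our graphs are not locally finite.

\begin{proof}[Proof of Corollary \ref{sbe}]
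The existence of $G$ implies that $|Fc|$ grows at least linearly with $|c|$. So there is $L_1$ such that $(Fb|Fc)\ge|c|/L_1-L_1$ whenever $b$ and $c$ are adjacent. For small $\kappa>0$ and any finite sequence of vertices $c_0,\dots,c_n$, the estimate that underlies the construction of visual metrics \cite[III.H.3.21]{BH} gives
\[
e^{-\kappa(c_0|c_n)}\le 2\sum_j e^{-\kappa(c_j|c_{j+1})}.
\]
Apply this to the image of a geodesic $[b,c]$. The $j$-th vertex of this geodesic has norm at least $(b|c)+|j-j_0|$, for a fixed real number $j_0$. Summing a geometric series, we find $L_2$ with
\begin{equation}\label{holder}
(Fb|Fc)\ge (b|c)/L_1-L_2\qquad\text{for all }b,c .
\end{equation}
Hence $F$ extends to a H\"older map of the boundaries, and (\ref{holder}) persists at infinity with a larger $L_2$. The same holds for $G$. Sublinearly close maps have the same extension, so $F$ induces a uniform homeomorphism $\EL(S)\to\EL(S')$. By Theorem \ref{main}, it is induced by a unique isomorphism. Composing with the inverse of this isomorphism, we may assume that $S'=S$ and that $F$ is the identity on $\EL(S)$.

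Suppose that $d(Fc_n,c_n)\ge\eta|c_n|$, with $\eta>0$ and $|c_n|\to\infty$. Fix three points of $\EL(S)$, and translate them by an element of $\Gamma$ that takes $o$ near $c_n$. Two of the translates, say $\lambda_n$ and $\mu_n$, are such that $c_n$ is at bounded distance from the three sides of the triangle $(o,\lambda_n,\mu_n)$.

Pass to an asymptotic cone of $\C(S)$ based at $o$, with scales $|c_n|$. It is a real tree, on which $F$ induces a bilipschitz homeomorphism $F_\omega$ fixing the base point. The rays $[o,\lambda_n)$ and $[o,\mu_n)$ give two rays of the tree, which separate exactly at the point $c_\omega=(c_n)$. Let $\ell$ be either of them. Then $F_\omega(\ell)$ is a ray from the base point. By (\ref{holder}), and because $F$ fixes $\lambda_n$ and $\mu_n$, it shares arbitrarily long initial segments with $\ell$. So $F_\omega(\ell)=\ell$. Therefore $F_\omega$ fixes $c_\omega$, whereas it should move it by at least $\eta$. This contradiction shows that $F$ is sublinearly close to the identity.
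\end{proof}

The last proof is a standard argument about complete metric spaces; compare \cite{Woo}.

\begin{proof}[Proof of Corollary \ref{samuel}]
Two subsets of $\EL(S)$ have disjoint closures in $\widehat{\EL}(S)$ if and only if they are at positive distance. By Efremovi\v c's lemma \cite{Efr}, a sequence which is not Cauchy has two subsequences at positive distance from each other. Since $\EL(S)$ is complete, a sequence of $\EL(S)$ can thus converge in $\widehat{\EL}(S)$ only to a point of $\EL(S)$. As $\EL(S)$ is dense and metrizable, it is therefore exactly the set of points of $\widehat{\EL}(S)$ that have a countable basis of neighbourhoods.

So a homeomorphism of $\widehat{\EL}(S)$ preserves $\EL(S)$, and it preserves the relation of being at positive distance. By Efremovi\v c's theorem \cite{Efr}, its restriction to $\EL(S)$ is a uniform homeomorphism. Conversely, every uniform homeomorphism of $\EL(S)$ has a unique extension to a homeomorphism of $\widehat{\EL}(S)$. It remains to apply Corollary \ref{global}.
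\end{proof}

\end{document}
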